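\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{claim}{\bf Claim}
\newenvironment{proof}{\noindent{\bf Proof.}\ }{\hfill$\Box$\par\bigskip}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dom}{\mathcal D}

\title{Typical fullerene graphs have $\Theta(p^{-43/60}\beta^p)$ perfect matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Fullerene graphs are the 3-connected cubic plane graphs whose faces have length five or six. We prove an asymptotic formula for the number of their perfect matchings. A fullerene graph with $p$ vertices and non-degenerate shape has $(C+o(1))\,p^{-43/60}\beta^p$ perfect matchings, where $\beta=1.1753\ldots$ and $C$ is given by the determinant of a differential operator on the surface of the graph. The formula covers all but an arbitrarily small proportion of fullerene graphs, including the icosahedral ones.
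\end{abstract}

\section{Introduction}
Fullerenes are closed cages of carbon atoms, first observed in 1985 \cite{KHBCS}. Their atoms and bonds form \emph{fullerene graphs}, that is, 3-connected cubic plane graphs in which twelve faces are pentagons and all the others are hexagons. A possible arrangement of the double bonds, or \emph{Kekul\'e structure}, is a \emph{perfect matching}: a set of edges that covers each vertex exactly once. We write $m(G)$ for the number of perfect matchings of $G$, and $p$ for the number of its vertices.

The first general lower bounds on $m(G)$ for fullerene graphs were linear in $p$, see \cite{ZZ}. Kardo\v s, Kr\'al', Mi\v skuf and Sereni \cite{KKMS} used the Four Color Theorem to prove that $m(G)\ge 2^{(p-380)/61}$, and Qian, Liang and Bai \cite{QLB} improved the bound to $2^{(p-1820)/47.29}$. Exponential lower bounds are now known for all bridgeless cubic graphs \cite{CS,EKKKN}, but they are exponentially far from the upper bounds for fullerene graphs \cite{BF}. Behmaram and Boutillier \cite{BB} computed the growth rates of a family of nanotubes. They suggested that a fullerene whose pentagons are far apart should behave like the hexagonal lattice, whose growth rate per vertex is
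\[
\beta=\exp\Bigl(\frac1{8\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\log|1+e^{ix}+e^{iy}|\,dx\,dy\Bigr)=1.1753\ldots
\]

Cardy and Peschel \cite{CP} predicted that conical points multiply the partition function of a critical lattice model by a power of its size. Such formulas have been proved for determinants of discrete Laplacians, by Kenyon \cite{K1} for rectilinear domains and by Izyurov and Khristoforov \cite{IK} for surfaces glued from triangles or squares. These results do not apply to perfect matchings of fullerene graphs, which are not bipartite.

In this paper, we find the asymptotic value of $m(G)$ for every fullerene graph whose shape is not degenerate. The growth rate is indeed $\beta$, each pentagon contributes a factor $p^{-43/720}$, and the remaining bounded factor is a regularized determinant. The hypothesis excludes thin tubes and tight clusters of pentagons, but it holds for all but an arbitrarily small proportion of fullerene graphs.

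Several ideas in the proof come from earlier work. The description of a fullerene by a Dirac operator originates in physics \cite{GGV}, and our last step follows the heat kernel scheme of \cite{IK}. Claim~\ref{c:sing} uses the discrete exponentials of \cite{K2}. Singularities of order $z^{-1/2}$, and uniqueness arguments that integrate their squares, are familiar from the Ising model \cite{CHI}. For the hexagonal lattice, identity (\ref{e:faces}) is a factorization studied by Dynnikov and Novikov \cite{DN}.

\section{Main result}
Let $G$ be a fullerene graph with $p$ vertices. Replace each vertex $v$ by an equilateral triangle $\Delta_v$ of area $1/p$ with center $v$, and glue the triangles of adjacent vertices along a side. We obtain an oriented sphere $X$ of area one, on which the edges of $G$ have length $\eps$, where
\[
\eps^2=\frac{4}{3\sqrt3\,p}.
\]
The corners of the triangles are the centers of the faces of $G$. The surface $X$ is flat except at the centers of the pentagons, which are \emph{cone points} of angle $5\pi/3$. Let $X^\circ$ be $X$ without the cone points, and let $r(x)$ be the distance from $x$ to the nearest cone point.

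We call $G$ \emph{$\delta$-round} if the discs of radius $\delta$ around the cone points are disjoint embedded cones, and every $x\in X^\circ$ is the center of an embedded Euclidean disc of radius $\min(\delta,r(x))$. This property depends only on $X$.

Our formula involves a positive self-adjoint operator $L=L(G)$, defined before Claim~\ref{c:op}. It is a multiple of the Laplacian on a flat vector bundle of rank four over $X^\circ$, with a specific condition at the cone points. As usual, $\det L=\exp(-\zeta'(0))$, where $\zeta$ is the analytic continuation of $\zeta(w)=\Tr L^{-w}$.

\begin{theorem}\label{th:1}
There is an absolute constant $C_0>0$ with the following property. Let $\delta>0$, and let $G$ be a $\delta$-round fullerene graph with $p$ vertices, where $p$ is sufficiently large in terms of $\delta$. Then
\[
m(G)=C_0\,\bigl(\det L(G)\bigr)^{1/4}\,p^{-43/60}\,\beta^p\,\bigl(1+O(p^{-1/500})\bigr),
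\]
and $\log\det L(G)=O(1)$. The implied constants depend only on $\delta$.
\end{theorem}

\begin{proof}
We write $m(G)$ as the Pfaffian of a matrix $K$, and show that the small eigenvalues of $K/\eps$ are close to those of a Dirac operator $D$ on $X$. The condition that $D$ must satisfy at the cone points is dictated by an explicit solution of $K\sigma=0$ around a pentagon. The other eigenvalues contribute only local terms, and we combine the two parts by means of heat kernels. Throughout, $C$ and $\kappa$ denote positive constants that depend only on $\delta$ and may change from line to line.

\paragraph{The matrix and its flat modes.}
Orient $G$ so that every face has an odd number of clockwise edges. Put $K(u,v)=-K(v,u)=1$ for each edge directed from $u$ to $v$, and let the other entries be zero. By Kasteleyn's theorem \cite{Ka}, such an orientation exists and $\det K=m(G)^2$. Hence
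\[
m(G)^4=\det(-K^2).
\]
\emph{Switching} at a vertex reverses its three edges, which conjugates $K$ by a diagonal sign matrix. On a simply connected patch, two orientations with the same parity of clockwise edges on each face differ by switchings.

Let $\omega=e^{2\pi i/3}$. For $v=(v_0,v_1,v_2)\in\mathbb Z^3$ put
\[
z(v)=v_0+v_1\omega+v_2\omega^2,\qquad \eta(v)=\omega^{v_1+2v_2}.
\]
The triples with sum $1$, $-1$ and $0$, placed at the points $z(v)$, are the black vertices, the white vertices and the face centers of the hexagonal lattice $H$. The neighbors of a black vertex $x$ are $x-(1,1,1)+e_k$ for $k=0,1,2$. We direct all edges of $H$ from black to white, and again write $K$ for the matrix.

A \emph{flat mode} is a real function $h$ on the vertices of $H$ such that $Kh=0$ and, in every hexagon, $h$ sums to zero over the three black vertices and over the three white vertices. Each color class is a triangular lattice, and these conditions say that $h$ sums to zero on each of its elementary triangles. So $h$ is determined by its values at any four consecutive vertices of a hexagon, and the flat modes are the functions
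\[
h=\re(a\eta)\ \text{on black vertices},\qquad h=\re(b\eta)\ \text{on white vertices},
\]
with $a,b\in\mathbb C$. We write $h=(a,b)$. The mean square of $h$ over any hexagon is $|h|^2=(|a|^2+|b|^2)/4$.

A \emph{section} $\Psi$ assigns a flat mode $\Psi(z)=(a(z),b(z))$ to each point $z$. If $a$ and $b$ are real-affine, a direct computation shows that $K$ acts on the function $v\mapsto\Psi(z(v))(v)$ exactly as the operator
\[
D\Psi=3\,(\bar\partial b,\ \partial a)
\]
acts on $\Psi$. This operator is formally skew-symmetric. For every real function $g$,
\begin{equation}\label{e:symbol}
D^2=\tfrac94(\partial_x^2+\partial_y^2),\qquad |D(g\Psi)-gD\Psi|=\tfrac32\,|\nabla g|\,|\Psi|.
\end{equation}

The translation by a face center $w$ commutes with $K$ and multiplies $(a,b)$ by $\eta(w)$. Let $\rho$ be the rotation by $\pi/3$ around the origin. Put $(T\psi)(v)=\psi(\rho v)$ for black $v$ and $(T\psi)(v)=-\psi(\rho v)$ for white $v$. Then $T$ commutes with $K$. Since $\eta(\rho v)=\omega^{v_0+v_1+v_2}\overline{\eta(v)}$, it acts on sections by
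\begin{equation}\label{e:T}
(T\Psi)(z)=\bigl(\bar\omega\,\overline{b(\rho z)},\ -\omega\,\overline{a(\rho z)}\bigr).
\end{equation}

The surface $X^\circ$ is covered by orientation-preserving charts that identify parts of $G$, after switching, with parts of $\eps H$. Two charts differ by a translation, a power of $T$ and a sign. These maps preserve the norm of flat modes and commute with $D$. Hence the flat modes form a flat real vector bundle of rank four over $X^\circ$, and $D$ acts on its sections.

To describe a pentagon, lift $H$ to the universal cover of $\mathbb C\setminus\{0\}$, on which $z=re^{i\theta}$ with $\theta\in\mathbb R$. The functions with $T^5\psi=\psi$ are the functions on the infinite graph $H_5$ that has one pentagon and otherwise only hexagons, and $K$ descends to $H_5$. Reversing all edges of $G$ changes the parity of every pentagon and of no hexagon, and it does not change $K^2$. So we may assume that, around \emph{every} pentagon, the matrix of $G$ agrees with that of $H_5$ up to switching. Sections near a cone point are then the sections on the cover with $T^5\Psi=\Psi$.

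\paragraph{A singular solution.}
The section
\[
S(z)=\bigl(-\bar z^{-1/2},\ i z^{-1/2}\bigr)
\]
satisfies $DS=0$ and, by (\ref{e:T}), also $TS=S$. It has an exact counterpart on the lattice.

\begin{claim}\label{c:sing}
There is a real function $\sigma$ on $H_5$ that is non-zero on the pentagon and satisfies $K\sigma=0$, $T\sigma=\sigma$ and $\sigma(v)=S(z(v))(v)+O(|z(v)|^{-3/2})$.
\end{claim}

For a white vertex $y$ of the cover with $z=z(y)=re^{i\theta}$, put
\[
E_y(\lambda)=\prod_{k=0}^2\bigl(\omega^k(\lambda-\omega^k)\bigr)^{y_k},\qquad
\sigma(y)=\frac{i}{2\sqrt\pi}\int\lambda^{-1/2}E_y(\lambda)\,d\lambda .
\]
The integral is along the ray $\lambda=\tau e^{i\theta}$, $\tau>0$, and $\lambda^{-1/2}=\tau^{-1/2}e^{-i\theta/2}$. We have $y_k=(2r\cos\theta_k-1)/3$, where $\theta_k=\theta-2\pi k/3$. Thus $\omega^k$ is a pole only if $\cos\theta_k<0$. Also $E_y=O(1/\lambda)$ at infinity. So the integral converges, and it does not change if the ray is turned by at most $\pi/3$.

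We can therefore use a common ray for the three neighbors of a black vertex. Since $\sum_k\omega^k(\lambda-\omega^k)=0$, we get $K\sigma=0$ at black vertices. The identity $E_{\rho^2y}(\omega\lambda)=\omega E_y(\lambda)$ gives $\sigma(\rho^2y)=-\sigma(y)$. Put $\sigma(x)=\sigma(\rho x)$ for black $x$. Then $T\sigma=\sigma$, and hence $K\sigma=0$ everywhere. For $y=(-1,0,0)$ and $\theta=\pi$, the integral gives $\sigma(y)=\sqrt\pi/2\ne0$.

Since $E_y(1/\bar\lambda)=-\bar\lambda\,\overline{E_y(\lambda)}$, the part of the integral with $\tau>1$ is minus the conjugate of the part with $\tau<1$. Thus $\sigma$ is real, and
\[
\sigma(y)=\frac1{\sqrt\pi}\im\Bigl(\overline{\eta(y)}\int_{\tau<1}\lambda^{-1/2}\prod_k(1-\lambda\omega^{-k})^{y_k}\,d\lambda\Bigr).
\]
As $\sum_k\cos\theta_k=0$, the logarithm of the modulus of the product is
\[
-\frac13\log|1-\lambda^3|+\frac r3\sum_k\cos\theta_k\,\log\Bigl(1-\frac{2\tau\cos\theta_k}{1+\tau^2}\Bigr)
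\le-\frac13\log(1-\tau^3)-\frac{r\tau}4 .
\]
Here we used $x\log(1-ux)\le-ux^2/2$ for $|x|\le1$ and $0\le u<1$. So the range $\tau>r^{-1/2}$ contributes $O(e^{-\sqrt r/4})$. For large $r$ and $\tau\le r^{-1/2}$, the product equals $e^{-r\tau}(1+O(r\tau^2))$, because $\lambda\sum_ky_k\omega^{-k}=r\tau$. Therefore
\[
\sigma(y)=\im\bigl(\overline{\eta(y)z^{-1/2}}\bigr)+O(r^{-3/2})=\re\bigl(iz^{-1/2}\eta(y)\bigr)+O(r^{-3/2}).
\]
The estimate at black vertices follows by applying $T$. This proves Claim~\ref{c:sing}.

\paragraph{The operator on the surface.}
For sections, $\|\cdot\|$ denotes the $L^2$ norm. Let $W$ be the space of sections $\Phi$ on $X^\circ$ with $\|\nabla\Phi\|<\infty$. Fix a smooth cutoff $\chi(r)$ that equals $1$ for $r\le\delta/2$ and $0$ for $r\ge3\delta/4$. For each pentagon $P$, let $S_P$ be the section $\chi S$ around its center. Then $S_P\notin W$, and $DS_P$ is smooth with compact support in $X^\circ$. Let $\Dom$ consist of the sections
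\begin{equation}\label{e:dec}
\Psi=\Phi+\sum_Pc_PS_P,\qquad \Phi\in W,\quad c=(c_P)\in\mathbb R^{12}.
\end{equation}
We give $D$ the domain $\Dom$, and we define $L(G)=-D^2$.

\begin{claim}\label{c:op}
The operator $D$ is skew-adjoint and has a compact inverse. Every section {\rm(\ref{e:dec})} satisfies
\begin{gather}
\|D\Phi\|=\tfrac32\|\nabla\Phi\|,\qquad \|\Phi/r\|\le C\|\nabla\Phi\|,\label{e:hardy}\\
|c|^2\le C\,\|\Psi\|\,\|D\Psi\|,\label{e:res}\\
\|\Psi\|+\|\nabla\Phi\|+|c|\le C\,\|D\Psi\|.\label{e:apriori}
\end{gather}
\end{claim}

We first separate variables on the infinite cone. Complexify the bundle by treating $\bar a,\bar b$ as independent coordinates $a^*,b^*$. The operator $D$ acts on $U=(a,b)$ and on $U'=(b^*,a^*)$ by the same formula. By (\ref{e:T}), the two orthogonal subspaces $U'=\pm iU$ are invariant under $T$, which acts on them by
\[
U\mapsto\pm\bigl(e^{-i\pi/6}a(\rho z),\ e^{i\pi/6}b(\rho z)\bigr).
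\]
Hence the sections with $T^5\Psi=\Psi$ split into orthogonal \emph{channels}
\[
U=r^{-1/2}\bigl(g_1(r)e^{i(\nu+1/2)\theta},\ g_2(r)e^{i(\nu-1/2)\theta}\bigr)
\]
with $e^{5\pi i\nu/3}=\pm1$. Over the two signs, every $\nu\in\frac35\mathbb Z$ occurs exactly once. In channel $\nu$, the operator $D$ acts on $L^2(dr)^2$ by
\begin{equation}\label{e:chan}
(g_1,g_2)\mapsto\tfrac32\bigl(g_2'-\nu g_2/r,\ g_1'+\nu g_1/r\bigr).
\end{equation}

All the angular frequencies $\nu\pm\frac12$ have absolute value at least $\frac1{10}$. So
\begin{equation}\label{e:ten}
\|\Phi/r\|\le10\,\|\nabla\Phi\|\quad\text{on each of the twelve discs of radius $\delta$.}
\end{equation}
The rest of $X$ is covered by boundedly many overlapping Euclidean discs of radius comparable to $\delta$. The Poincar\'e inequality on these discs gives the second part of (\ref{e:hardy}). It follows, by cutting off near the cone points, that smooth sections with compact support in $X^\circ$ are dense in $W$. For such sections, the first part of (\ref{e:hardy}) follows from (\ref{e:symbol}) by integration by parts.

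The form $\Omega=\bar a\,b\,dz$ is invariant under translations, $T$ and the change of sign, so it is well defined on $X^\circ$. Its derivative is
\[
d\Omega=2i\,\bigl(\overline{\partial a}\;b+\bar a\,\bar\partial b\bigr)\,dx\,dy .
\]
This density is bounded by $C|\Psi||D\Psi|$, and its imaginary part is $\frac83\langle\Psi,D\Psi\rangle$. If $\Phi$ has compact support in $X^\circ$, then $\Omega=-ic_P^2\,dz/z$ near the center of $P$, and Stokes' theorem gives
\[
\int_Xd\Omega=-\frac{5\pi}3\sum_Pc_P^2 .
\]
By density, this holds for all $\Phi\in W$. It implies (\ref{e:res}), and its imaginary part shows that $D$ is skew-symmetric on $\Dom$. By (\ref{e:hardy}), $\|\Psi\|+\|\nabla\Phi\|\le C(\|D\Psi\|+|c|)$. Together with (\ref{e:res}), this yields (\ref{e:apriori}).

If $\nu\ne0$, then $|\nu|\ge\frac35$, so the null solution of (\ref{e:chan}) of size $r^{-|\nu|}$ is not square integrable at zero. By Weyl's limit point criterion, (\ref{e:chan}) is essentially skew-adjoint on $C_c^\infty(0,\infty)^2$. The section $S$ lies in the channel $\nu=0$, where (\ref{e:dec}) amounts to the skew-adjoint boundary condition
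\begin{equation}\label{e:bc}
(g_1(0),g_2(0))\in\mathbb C\cdot(-1,i).
\end{equation}
So $D$ is skew-adjoint on the cone, and by a partition of unity also on $X$. Its inverse exists and is compact by (\ref{e:hardy}), (\ref{e:apriori}) and Rellich's theorem. This proves Claim~\ref{c:op}.

\medskip
Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $L$. By (\ref{e:apriori}), $\lambda_1\ge\kappa$. The next computation is the source of the exponent.

\begin{claim}\label{c:heat}
For $0<s\le1$,
\[
\Tr e^{-sL}=\frac4{9\pi s}+\frac{43}{15}+O(e^{-\kappa/s}).
\]
\end{claim}

The group $e^{uD}$ has finite propagation speed by (\ref{e:symbol}), and
\begin{equation}\label{e:wave}
e^{sD^2}=\frac1{\sqrt{4\pi s}}\int_{\mathbb R}e^{uD}e^{-u^2/4s}\,du .
\end{equation}
So the standard localization of the heat trace applies \cite{Ch,CGT}. Up to $O(e^{-\kappa/s})$, we may use the heat kernel of the infinite cone near the cone points, and that of the plane elsewhere. The plane has trace density $4/(9\pi s)$, and $X$ has area one. It remains to show that the integral over the cone of its trace density minus $4/(9\pi s)$ equals $43/180$.

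By (\ref{e:chan}), in channel $\nu$ the operator $L$ is $\frac94$ times the direct sum of the two Bessel operators $-\partial_r^2+(\mu^2-\frac14)/r^2$ with $\mu=|\nu\pm\frac12|$. For $\nu\ne0$ these are the Friedrichs extensions. Suppose first that this were also true for $\nu=0$. In the variable $u=2r^2/(9s)$, the Bessel operator of order $\mu$ has trace density $\frac12e^{-u}I_\mu(u)\,du$, and the subtracted term is $\frac53\,du$. Insert the factor $e^{-u(\cosh x-1)}$ and use
\[
\int_0^\infty e^{-u\cosh x}I_\mu(u)\,du=\frac{e^{-\mu x}}{\sinh x},\qquad
\sum_{\nu,\pm}e^{-|\nu\pm1/2|x}=\frac{2\cosh(x/5)}{\sinh(3x/10)} .
\]
The required integral would then be
\[
\lim_{x\to0}\Bigl(\frac{\cosh(x/5)}{\sinh x\,\sinh(3x/10)}-\frac5{3(\cosh x-1)}\Bigr)=-\frac{47}{180}.
\]

In the channel $\nu=0$, the Friedrichs extension has two Dirichlet conditions. The actual domain of $L$ imposes (\ref{e:bc}) both on $(g_1,g_2)$ and on $(g_2',g_1')$. This is a Neumann condition on the component along $(-1,i)$ and a Dirichlet condition on the orthogonal component. On a half-line, the Neumann and Dirichlet heat kernels differ on the diagonal by a function of integral $\frac12$. Since $\frac12-\frac{47}{180}=\frac{43}{180}$, Claim~\ref{c:heat} follows.

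\medskip
Taking the Mellin transform, we obtain for $0<s\le1$ that
\begin{equation}\label{e:zeta}
\log\det L=\frac4{9\pi s}-\frac{43}{15}(\log s+\gamma)-\int_s^\infty\Tr e^{-uL}\,\frac{du}u+O(e^{-\kappa/s}),
\end{equation}
where $\gamma$ is Euler's constant. For $s=1$, this shows that $\log\det L=O(1)$.

\paragraph{Comparing the graph with the surface.}
For a function $\psi$ on the vertices of $G$, put $\|\psi\|^2=\frac1p\sum_v\psi(v)^2$. Let $K_\eps=K/\eps$. A section is turned into a function by averaging:
\[
(R\Psi)(v)=p\int_{\Delta_v}\Psi(x)(v)\,dx .
\]
Clearly $\|R\Psi\|\le C\|\Psi\|$. Let $\sigma_P$ be the function $\eps^{-1/2}\chi\sigma$ around the pentagon $P$. By Claim~\ref{c:sing}, $|\sigma_P-RS_P|\le C\eps r^{-3/2}$ at every vertex. Since $K\sigma=0$,
\[
(K_\eps\sigma_P)(v)=\sum_uK(v,u)\,\frac{\chi(u)-\chi(v)}\eps\;\eps^{-1/2}\sigma(u).
\]
This vanishes where $r<\delta/3$, and elsewhere it equals $(RDS_P)(v)+O(\eps)$. Hence
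\begin{equation}\label{e:sig}
\|\sigma_P-RS_P\|+\|K_\eps\sigma_P-RDS_P\|\le C\eps^{1/2}.
\end{equation}

\begin{claim}\label{c:maps}
There are linear maps $R'$, from the domain of $L$ to functions on $G$, and $J$, from functions on $G$ to $\Dom$, such that the following hold.
\begin{itemize}
\item[\rm(a)] $\bigl|\,\|R\Psi\|^2-\|\Psi\|^2\bigr|\le C\eps^{1/2}\|D\Psi\|^2$ for all $\Psi\in\Dom$.
\item[\rm(b)] $\|R'\Psi-R\Psi\|+\|K_\eps R'\Psi-RD\Psi\|\le C\eps^{1/40}\|L\Psi\|$.
\item[\rm(c)] $\|DJ\psi\|\le CN$ and $\|\psi-RJ\psi\|\le C\eps^{1/2}N$, where $N=\|\psi\|+\|K_\eps\psi\|$.
\end{itemize}
\end{claim}

(a) Let $\|D\Psi\|=1$. The \emph{star} of a face is the union of the triangles of its vertices. Each of $\|R\Psi\|^2$ and $\|\Psi\|^2$ is one third of a sum over the stars. By (\ref{e:hardy}) and (\ref{e:apriori}), the stars that meet the set $\{r<\eps\}$ contribute $O(\eps)$. On any other star, the two contributions are equal if $\Psi$ is constant. By the Poincar\'e inequality, they differ in general by at most $C\eps\|\Psi\|\|\nabla\Psi\|$, with the norms taken over the star. The norm of $\nabla\Psi$ over $\{r\ge\eps\}$ is $O(\eps^{-1/2})$, so (a) follows from the Cauchy--Schwarz inequality.

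(b) Let $\|L\Psi\|=1$, and write $\Psi$ as in (\ref{e:dec}). The section $F=D\Phi=D\Psi-\sum c_PDS_P$ belongs to $\Dom$, and $\|DF\|\le C$. By (\ref{e:hardy}) and (\ref{e:apriori}) applied to $F$, we have $\|r^{-1/4}F\|\le C$.

For small $r_0>0$, put $\Phi_0=\max(r,r_0)^{-1/20}\chi\Phi$. By (\ref{e:symbol}), (\ref{e:hardy}) and (\ref{e:ten}),
\[
\tfrac32\|\nabla\Phi_0\|=\|D\Phi_0\|\le C+\tfrac3{40}\|\Phi_0/r\|\le C+\tfrac34\|\nabla\Phi_0\| .
\]
Using (\ref{e:ten}) again and letting $r_0\to0$, we get $\|r^{-21/20}\Phi\|\le C$.

Let $\Phi_1$ be $\Phi$ times a smooth cutoff that equals $0$ for $r\le\eps^{1/2}$ and $1$ for $r\ge2\eps^{1/2}$. The two weighted bounds give
\[
\|\Phi-\Phi_1\|+\|D\Phi-D\Phi_1\|\le C\eps^{1/40}.
\]
Moreover, $\frac94\|\nabla^2\Phi_1\|=\|D^2\Phi_1\|\le C\eps^{-1/2}$, by integration by parts, the Leibniz rule and (\ref{e:hardy}).

The value of $K_\eps R\Phi_1-RD\Phi_1$ at $v$ depends only on $\Phi_1$ on $\Delta_v$ and the three adjacent triangles. It vanishes if $\Phi_1$ is affine there. Subtracting the best affine approximation on these triangles, we get
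\[
\|K_\eps R\Phi_1-RD\Phi_1\|\le C\eps\|\nabla^2\Phi_1\|\le C\eps^{1/2}.
\]
In view of (\ref{e:sig}), the map $R'\Psi=R\Phi_1+\sum c_P\sigma_P$ satisfies (b).

(c) For a face $f$, let $K_f$ be the part of $K$ formed by the edges of $f$. Every path with two edges lies on exactly one face, and every vertex lies on three faces. Hence every function $\varphi$ satisfies
\begin{equation}\label{e:faces}
\sum_v(K\varphi)(v)^2=\sum_fQ_f,\qquad Q_f=\sum_{v\in f}\bigl((K_f\varphi)(v)^2-\varphi(v)^2\bigr).
\end{equation}
For a hexagon, seen in a chart, $Q_f$ is the square of the sum of $\varphi$ over the black vertices plus the square of its sum over the white vertices.

On a pentagon $P$ we have $K_P=T-T^{-1}$, so the form $Q_P$ has the eigenvalues $4\sin^2(2\pi j/5)-1$ for $j=0,\dots,4$. Only the one with $j=0$ is negative, and by Claim~\ref{c:sing} its eigenvector is the restriction of $\sigma_P$ to $P$. The other four exceed $\frac13$. Given $\psi$, choose the numbers $c_P$ so that $\varphi=\psi-\sum c_P\sigma_P$ is orthogonal to this eigenvector on every pentagon. For this $\varphi$ all the terms $Q_f$ are non-negative, and $Q_P\ge\frac13\sum_{v\in P}\varphi(v)^2$.

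For a hexagon $f$, let $h_f$ be the flat mode closest to $\varphi$ on $f$. For a pentagon, let $h_f=0$. In both cases $\sum_{v\in f}(\varphi-h_f)(v)^2\le CQ_f$. If faces $f$ and $f'$ share an edge $xy$, then
\begin{equation}\label{e:loc}
|h_f-h_{f'}|^2\le C\bigl(Q_f+Q_{f'}+(K\varphi)(x)^2+(K\varphi)(y)^2\bigr).
\end{equation}
Indeed, both sides are non-negative quadratic forms in boundedly many variables, and there are only two types of such a pair of faces. So it suffices to show that the left side vanishes when the right side does. Let $f$ be a hexagon. The modes $h_f$ and $h_{f'}$ agree with $\varphi$ on $f$ and on $f'$, respectively. As $K\varphi$ and $Kh_{f'}$ vanish at $x$ and $y$, the mode $h_{f'}$ agrees with $\varphi$ also at the other neighbors of $x$ and $y$ on $f$. Thus $h_f$ and $h_{f'}$ agree at four consecutive vertices of $f$, and they are equal.

Let $\Phi\in W$ be the section that is affine on each triangle and takes the value $h_f$ at the center of each face $f$. Summing the local bounds and using (\ref{e:faces}), we obtain
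\[
\|\nabla\Phi\|+\eps^{-1}\|\varphi-R\Phi\|\le C\|K_\eps\varphi\|\le C(N+|c|).
\]
Put $J\psi=\Phi+\sum c_PS_P$. By (\ref{e:sig}), the two bounds in (c) hold with $N+|c|$ in place of $N$. Then (a) gives $\|J\psi\|\le C(N+\eps^{1/4}|c|)$. Now (\ref{e:res}) yields
\[
|c|^2\le C\,(N+\eps^{1/4}|c|)(N+|c|).
\]
Since $\eps$ is small, $|c|\le CN$. This proves Claim~\ref{c:maps}.

\medskip
Put $\alpha=1/1200$ and $s_0=\eps^{\alpha/2}$.

\begin{claim}\label{c:spec}
For all $s\ge s_0$, we have $\Tr e^{sK_\eps^2}=\Tr e^{-sL}+O(\eps^{7\alpha}e^{-\kappa s})$.
\end{claim}

Let $\mu_1\le\dots\le\mu_p$ be the eigenvalues of $-K_\eps^2$, and put $\mu_j=\infty$ for $j>p$. We show that
\begin{equation}\label{e:eig}
|\mu_j-\lambda_j|\le C\eps^{8\alpha}\qquad\text{if }\min(\mu_j,\lambda_j)\le\eps^{-\alpha}.
\end{equation}

Suppose that $\lambda_j\le\eps^{-\alpha}$, and let $\Psi$ be a unit vector in the span of the first $j$ eigensections. By Claim~\ref{c:maps}(a) and (b),
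\[
\|R'\Psi\|=1+O(\eps^{29\alpha}),\qquad \|K_\eps R'\Psi\|\le\sqrt{\lambda_j}+O(\eps^{29\alpha}).
\]
The min-max principle gives $\mu_j\le\lambda_j+C\eps^{8\alpha}$.

Suppose next that $\mu_j\le\eps^{-\alpha}$, and let $\psi$ be a unit vector in the span of the first $j$ eigenvectors. Then $N\le2\eps^{-\alpha/2}$. Let $\Pi$ be the projection onto the eigensections of $L$ with eigenvalue at most $\eps^{-20\alpha}$. By (c), $\|J\psi-\Pi J\psi\|\le C\eps^{10\alpha}N$. So (a) and (c) give $\|\Pi J\psi\|=1+O(\eps^{10\alpha}N)$. For a unit vector $\Xi$ in the range of $\Pi$, the polarized form of (a), together with (c) and (b), gives
\begin{align*}
\langle D\Pi J\psi,\Xi\rangle=-\langle J\psi,D\Xi\rangle
&=-\langle\psi,RD\Xi\rangle+O(\eps^{10\alpha}N)\\
&=\langle K_\eps\psi,R'\Xi\rangle+O(\eps^{10\alpha}N).
\end{align*}
As $\|R'\Xi\|=1+O(\eps^{10\alpha})$, we get $\|D\Pi J\psi\|\le\sqrt{\mu_j}+O(\eps^{10\alpha}N)$. The min-max principle gives $\lambda_j\le\mu_j+C\eps^{8\alpha}$, and (\ref{e:eig}) follows.

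By Claim~\ref{c:heat}, (\ref{e:eig}) concerns $O(\eps^{-\alpha})$ indices. Each contributes $O(\eps^{8\alpha}e^{-\kappa s})$ to the difference of the traces. The other indices contribute at most $(p+\Tr e^{-sL/2})\exp(-s\eps^{-\alpha}/2)$, which is negligible for $s\ge s_0$. This proves Claim~\ref{c:spec}.

\paragraph{The determinant.}
On $H$, every diagonal entry of $e^{tK^2}$ equals
\[
q(t)=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\exp\bigl(-t\,|1+e^{ix}+e^{iy}|^2\bigr)\,dx\,dy .
\]
Laplace's method at the two zeros of $1+e^{ix}+e^{iy}$ gives $q(t)=1/(\sqrt3\,\pi t)+O(t^{-3/2})$ for $t\ge1$. Equivalently,
\begin{equation}\label{e:q}
p\,q(t)=\frac4{9\pi\eps^2t}+O(p\,t^{-3/2}).
\end{equation}
The formula $\log x=\int_0^\infty(e^{-t}-e^{-xt})\,dt/t$ and the definition of $\beta$ give
\begin{equation}\label{e:fru}
4\log m(G)-4p\log\beta=\int_0^\infty\bigl(p\,q(t)-\Tr e^{tK^2}\bigr)\frac{dt}t .
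\end{equation}

Suppose that two vertices, in any of the graphs $G$, $H$ and $H_5$, have the same neighborhood of radius $d$ up to switching. Then their diagonal entries of $K^j$ agree for $j\le d$, and their diagonal entries of $e^{tK^2}$ differ by at most
\[
C\min(1,t)\,\bigl(e^{-\kappa d}+e^{-\kappa d^2/t}\bigr).
\]
For $t\le1$, this follows from the power series and $\|K\|\le3$. For $t>1$, apply (\ref{e:wave}) to $K$, using the power series of $e^{uK}$ for $|u|\le d/10$ and the bound $\|e^{uK}\|=1$ otherwise. Consequently, the sum
\[
A(t)=\sum_{v\in H_5}\bigl(e^{tK^2}(v,v)-q(t)\bigr)
\]
converges, and $A(t)=O(t)$ as $t\to0$. The function $A$ does not depend on $G$.

Put $t_0=s_0/\eps^2$. Compare the vertices of $G$ where $r\le\delta/2$ with vertices of $H_5$, and the others with vertices of $H$. Since $G$ is $\delta$-round, we can take $d\ge\kappa/\eps$. We obtain
\begin{equation}\label{e:local}
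\Tr e^{tK^2}=p\,q(t)+12A(t)+O(\eps\min(1,t))\qquad\text{for }t\le2t_0.
\end{equation}

For $t_0\le t\le2t_0$, Claims \ref{c:heat} and \ref{c:spec} also apply, with $s=\eps^2t$. Comparing them with (\ref{e:q}) and (\ref{e:local}), we find that $12A(t)=\frac{43}{15}+O(\eps^{7\alpha})$ on this interval. Apply this to the duals of the regularly subdivided icosahedra, which have $20k^2$ vertices. They all have the same surface $X$, and their intervals $[t_0,2t_0]$ cover all large $t$. Hence $12A(t)=\frac{43}{15}+O(t^{-3\alpha})$ as $t\to\infty$. So there is an absolute constant $A_0$ such that
\[
12\int_0^tA(u)\,\frac{du}u=\frac{43}{15}\log t+A_0+O(t^{-3\alpha}).
\]

Return to the given graph $G$, and split the integral (\ref{e:fru}) at $t_0$. We use (\ref{e:local}) below $t_0$, and (\ref{e:q}) with Claim~\ref{c:spec} above $t_0$. The integral equals
\[
-\frac{43}{15}\log t_0-A_0+\frac4{9\pi s_0}-\int_{s_0}^\infty\Tr e^{-sL}\,\frac{ds}s+O(\eps^{5\alpha}).
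\]
By (\ref{e:zeta}) and $s_0/t_0=\eps^2$, we conclude that
\[
4\log m(G)=4p\log\beta+\log\det L+\frac{43}{15}(\log\eps^2+\gamma)-A_0+O(\eps^{5\alpha}).
\]
Since $\eps^2=4/(3\sqrt3\,p)$ and $\eps^{5\alpha}=O(p^{-1/480})$, the theorem follows.
\end{proof}

We combine Theorem \ref{th:1} with Thurston's description of triangulations of the sphere to determine the order of $m(G)$ for a typical fullerene graph.

\begin{corollary}
For every $\vartheta>0$ there are $\delta>0$ and $C$ such that, for all large $n$, a proportion of at least $1-\vartheta$ of the fullerene graphs with at most $n$ vertices are $\delta$-round and satisfy
\[
C^{-1}p^{-43/60}\beta^p\le m(G)\le C\,p^{-43/60}\beta^p .
\]
\end{corollary}

\begin{proof}
Thurston \cite{Th} constructed an Eisenstein lattice in $\mathbb C^{10}$ with a Hermitian form $Q$ of signature $(1,9)$, and a group $\Gamma$ of its automorphisms, with the following properties. The oriented triangulations of the sphere with all degrees at most six correspond to the $\Gamma$-orbits of lattice vectors with $Q>0$, and $Q$ is the number of triangles. The surface of area one is given by the image of the vector in $\Gamma\backslash\mathbb{CH}^9$, which has finite volume. The surfaces with twelve distinct cone points form an open subset $M$ of full measure.

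Let $B\subset\Gamma\backslash\mathbb{CH}^9$ be compact, with boundary of measure zero. Counting lattice points in a dilated region shows that $(c\operatorname{vol}B+o(1))\,n^{10}$ triangulations with at most $n$ triangles have their surface in $B$, where $c>0$ is a constant.

It remains to bound the contribution of each of the finitely many cusps. In suitable rational coordinates $(z_0,z',z_9)\in\mathbb C\times\mathbb C^8\times\mathbb C$, we have $Q=2\re(\bar z_0z_9)-Q'(z')$ with $Q'$ positive definite, and the neighborhoods of the cusp are given by $Q\ge Y|z_0|^2$. Using the stabilizer of the cusp, we may assume that $z'/z_0$ and $\im(z_9/z_0)$ are bounded. If $Q\le n$, then $0<|z_0|^2\le n/Y$. For each $z_0$ there are $O(|z_0|^{16})$ choices of $z'$. The coordinate $z_9$ then lies in a rectangle with sides $O(|z_0|)$ and $O(n/|z_0|)$, which gives $O(n)$ choices. The total is $O(n^{10}/Y^9)$.

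Thus a suitable compact subset of $M$ accounts for all but an arbitrarily small proportion of the triangulations. Its surfaces are $\delta$-round for a common $\delta$, and the corresponding triangulations with sufficiently many triangles are duals of fullerene graphs. Each fullerene graph gives one or two oriented triangulations, so the statement follows from Theorem \ref{th:1}.
\end{proof}

For a non-zero $\xi\in\mathbb Z[\omega]$, the \emph{Goldberg--Coxeter construction} multiplies all charts of a fullerene graph $G$ by $\xi$. It produces a fullerene graph $G_\xi$ with the same surface and $|\xi|^2$ times as many vertices. Applied to the dodecahedron, it gives all icosahedral fullerene graphs. Along such a family, the constant in our formula takes at most two values.

\begin{corollary}
Let $G$ be a fullerene graph, and let $p$ be the number of vertices of $G_\xi$. As $|\xi|\to\infty$,
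\[
m(G_\xi)=\bigl(c+O(p^{-1/500})\bigr)\,p^{-43/60}\beta^p,
\]
where $c>0$ depends only on $G$ and on whether $3$ divides $|\xi|^2$.
\end{corollary}

\begin{proof}
All the graphs $G_\xi$ are $\delta$-round for a common $\delta$. Fix a chart of $G$, and continue it along disjoint paths to the twelve cone points. The center of a pentagon $P$ then appears at a face center $w_P$ of $H$. For $G_\xi$, it appears at $\xi w_P$. The rule $T^5\Psi=\Psi$ and the section $S$ at this point are translates of those at the origin. The loops around the cone points generate the fundamental group of $X^\circ$. Hence $L(G_\xi)$ is determined by $X$, the numbers $\eta(\xi w_P)$ and the angle $\phi=\arg\xi$ by which the charts are turned.

The angle is immaterial. Indeed, the map
\[
(a,b)\mapsto\bigl(e^{-i\phi/2}a(e^{i\phi}z),\ e^{i\phi/2}b(e^{i\phi}z)\bigr)
\]
fixes $S$ and commutes with $D$, with $T$ and with multiplication by constants.

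For $\xi=j+k\omega$, we have $\eta(\xi w_P)=\eta(w_P)^{j+k}$ and $|\xi|^2\equiv(j+k)^2\pmod 3$. Since $G_{-\xi}=G_\xi$, we may assume that $j+k\equiv|\xi|^2\pmod3$. So $\det L(G_\xi)$ depends only on $G$ and on whether $3$ divides $|\xi|^2$, and Theorem \ref{th:1} completes the proof.
\end{proof}

\end{document}
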